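\documentclass[12pt]{amsart}
\usepackage[hmargin=22mm,top=28mm,bottom=28mm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]

\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{Doubly logarithmic growth in the Erd\H{o}s discrepancy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming GRH, we construct for each $N$ a completely multiplicative $g:\mathbb{N}\to\{-1,1\}$ whose partial sums up to $N$ have mean square $O(\log\log N)$. The Borwein--Choi--Coons example gives $\log N$. With values on the unit circle we obtain a doubly logarithmic bound for almost all partial sums at all scales below $N$, and we show unconditionally that it is optimal up to a triple logarithm. Over the $k$-free integers the answer is exponentially larger: unconditionally, every sequence of unit vectors has discrepancy at least a power of $\log N$.
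\end{abstract}

\maketitle

\section{Introduction.}
Tao \cite{tao} solved the Erd\H{o}s discrepancy problem by proving that
\begin{equation}\label{disc}
\max_{nd\leq N}\bigg\|\sum_{j\leq n}f(jd)\bigg\|
\end{equation}
tends to infinity for every sequence $f$ of unit vectors in a Hilbert space. The rate is not known. Erd\H{o}s expected at least $\log N$ for signs, and Tao suggested that $\sqrt{\log N}$ is the slowest possible rate for vectors. McNamara \cite{mcnamara} made the theorem quantitative, finding a sum of size $(\log\log x)^{1/484-o(1)}$ with $n\leq x$ and $d\leq e^x$.

Both predictions come from the example of Borwein, Choi and Coons \cite{bcc}: the character modulo $3$, redefined to be $-1$ at the prime $3$. Write $S_f(x)=\sum_{n\leq x}f(n)$. For this function $S_f(n)$ is a sum over the ternary digits of $n$, so up to $N$ both its maximum and its mean square have order $\log N$.

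The mean square is the quantity that drives the proof of Tao's theorem. The Polymath5 project reduced the problem to lower bounds for averages of $|S_f(n)|^2$, with $f$ completely multiplicative and of modulus $1$, and Tao obtained these bounds with logarithmic weights. His argument only uses short increments of $S_f$, so very large values of $S_f$ play no role. We therefore consider
\begin{equation*}
V(f;N):=\frac{1}{\log N}\sum_{n\leq N}\frac{\min(|S_f(n)|,\log N)^2}{n}.
\end{equation*}
The example above has $V(f;N)\asymp\log N$. Our first result says that the true minimum is $(\log\log N)^{1+o(1)}$. Below, $\log_2$ and $\log_3$ are iterated logarithms, and GRH is the Riemann hypothesis for the four Dirichlet $L$-functions modulo $5$.

\begin{theorem}\label{thm1} Let $N$ be large.

a) Every completely multiplicative $f$ with $|f|=1$ satisfies $V(f;N)\gg\log_2N$.

b) Assume GRH and fix $A\geq2$. There is a completely multiplicative $f$ with $|f|=1$ such that
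\begin{equation*}
V(f;N)\ll_A\log_2N\,\log_3N.
\end{equation*}
Moreover, for every $X\leq N$ we have $|S_f(n)|\ll_A\log_2N\log_3N$ for all but at most $X(\log N)^{-A}$ integers $n\leq X$.
\end{theorem}

The form of the reduction preferred by Polymath5 uses the plain mean square, with no weights and no truncation; see the last remark in Section 2 of \cite{tao}. There we reach $\log\log N$ with signs.

\begin{theorem}\label{thm2} Assume GRH. For every large $N$ there is a completely multiplicative function $g:\NN\to\{-1,1\}$ such that
\begin{equation*}
\frac1N\sum_{n\leq N}|S_g(n)|^2\ll\log_2N.
\end{equation*}
\end{theorem}

Now let $\mu_k^2$ be the indicator of the $k$-free integers. Aymone \cite{aymone} proved that $\mu_k^2g$ has unbounded partial sums when $g:\NN\to\{-1,1\}$ is completely multiplicative and $k=2,3$. The squarefree case is also due to Klurman, Mangerel, Pohoata and Ter\"av\"ainen \cite{kmpt}. These results give no rate. We remove multiplicativity, and we find that the growth is of a different order from that in Theorem \ref{thm1}.

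\begin{theorem}\label{thm3} There is an absolute constant $c>0$ such that the following holds for fixed $k\geq2$ and large $N$.

a) Let $f$ take values in a Hilbert space, with $\|f(n)\|=\mu_k^2(n)$. For $\epsilon>0$ and $1\leq H\leq(\log N)^c$, there are $d$, $n$ and $h\leq H$ with $d(n+h)\leq N$ and
\begin{equation*}
\bigg\|\sum_{j=n+1}^{n+h}f(jd)\bigg\|\gg_{k,\epsilon}H^{1/(2k)-\epsilon}.
\end{equation*}
In particular, the discrepancy \eqref{disc} is $\gg_k(\log N)^{c/(3k)}$.

b) Assume GRH and fix $A\geq2$. There is a completely multiplicative $g:\NN\to\{-1,1\}$ such that, for every $X\leq N$, we have $|S_{\mu_k^2g}(n)|\leq(\log N)^{O_A(\log_3N)}$ for all but at most $X(\log N)^{-A}$ integers $n\leq X$.
\end{theorem}

The exponent $1/(2k)$ is the one proposed in \cite{aymone} for the partial sums of $\mu_k^2g$. Part a) establishes it, in terms of the length of the sum, for arbitrary sequences and lengths up to a power of $\log N$. Part b) shows that for typical sums it fails soon beyond that range.

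Our upper bounds are conditional, they allow an exceptional set, and the functions depend on $N$. So they do not decide the predictions of Erd\H{o}s and Tao for the maximum \eqref{disc}, nor the $\Omega$-conjecture of \cite{aymone}. They do suggest the following, which we have not been able to prove.

\begin{conjecture} For every large $N$ there is a completely multiplicative $f$ with $|f|=1$ and $\max_{n\leq N}|S_f(n)|\leq(\log_2N)^{O(1)}$.
\end{conjecture}

The constructions start from a modified character. The high digits of $n$ change rarely, so their contribution to the partial sums can be cancelled by slight changes at the primes near $n$. The difficulty is that a change at $p$ reappears at every multiple $mp$, and these effects could grow from one scale to the next. We cancel them in advance for smooth $m$ by Dirichlet inversion. For all other $m$ they are small in almost all short intervals, \emph{whatever changes were made}. This allows us to choose the changes by a greedy rule. Greedy choices of $f(p)$ were tried numerically in Polymath5, and multiplicative functions with very small logarithmic sums are constructed in \cite{kms}. Our analytic tools are the mean square method of Selberg \cite{selberg} and Ramar\'e's identity as used in \cite{mr}.

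The lower bounds rest on the decoupling inequality of Pilatte \cite{pilatte}, which builds on \cite{hr}, in the form given by Tao and Ter\"av\"ainen \cite{tt}. We combine it with Tao's dilation argument \cite{taoelliott} and with an average over $d$ that replaces the Polymath5 reduction.

\section{Proofs of the main results}
\subsection*{Notation} Throughout, $N$ is large and $\LL=\log N$. The letters $p,q$ denote primes, $e(x)=e^{2\pi ix}$, and $\omega(r)$ counts the distinct prime factors of $r$. Bold letters are random variables. We fix a character $\chi$ of order $4$ modulo $5$ and put $\psi=\chi^2$. For a non-principal character $\xi$ modulo $5$, let $\xi^*$ be the completely multiplicative function with $\xi^*(5)=-1$ and $\xi^*(p)=\xi(p)$ otherwise. The \emph{blocks} of length $H$ are the intervals $B_j=(jH,(j+1)H]$ with $j\geq0$.

\subsection{Preliminaries} If $n=\sum_ln_l5^l$ in base $5$, then $S_{\xi^*}(n)=\sum_l(-1)^lS_\xi(n_l)$. Hence $|S_{\xi^*}(n)|\leq2\LL$ for $n\leq2N$. If $H\geq5$ is a power of $5$, then
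\begin{equation}\label{digits}
S_{\xi^*}(n)=S_{\xi^*}(H\lfloor n/H\rfloor)+S_{\xi^*}(n\bmod H),\qquad|S_{\xi^*}((j+1)H)-S_{\xi^*}(jH)|=1.
\end{equation}
Over a complete period the digits are independent, and the alternating signs keep the mean bounded. So for all $X\geq1$,
\begin{equation}\label{lowdigits}
S_{\xi^*}(n\bmod H)\ll\log H,\qquad\sum_{n\leq X}|S_{\xi^*}(n\bmod H)|^2\ll X\log H.
\end{equation}

GRH enters only through the next Lemma, which is proved in Appendix \ref{appA}.

\begin{lemma}\label{lemGRH} Assume GRH. Let $z\geq10$ and $H\geq z^2$ be real, and let $\xi$ be a character modulo $5$. Let $\lambda$ be one of the following measures on $(z,\infty)$:
\begin{equation*}
\sum_{q>z}\xi(q)(\log q)\delta_q-\ind_{\xi\text{ principal}}\,dy,\qquad\text{or}\qquad\sum_{q>z}\xi(q)\delta_q\quad(\xi\text{ non-principal}).
\end{equation*}
Let $|c(m)|\leq1$ and $\rho(E)=\sum_mc(m)\lambda(E/m)$. Then for $1\leq I\leq N/H$,
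\begin{equation*}
\sum_{1\leq j\leq I}|\rho(B_j)|\ll IH\LL^3z^{-1/2}.
\end{equation*}
\end{lemma}

The greedy rule is the following.

\begin{lemma}\label{lemgreedy} Let $s_j$ be complex numbers with $s_0=0$. Put $u_j=-s_j$ if $|s_j|\leq4$, and $u_j=-4s_j/|s_j|$ otherwise. Suppose that $|s_{j+1}-s_j-u_j|\leq2+|e_j|$ for $0\leq j<I$. Then at most $\sum_{j<I}|e_j|$ indices $j\leq I$ have $|s_j|>4$.
\end{lemma}
\begin{proof} Let $r_j=|s_j+u_j|=\max(|s_j|-4,0)$. If $r_{j+1}>0$, then $r_{j+1}\leq r_j-2+|e_j|$. So in all cases $r_{j+1}-r_j\leq|e_j|-2\cdot\ind_{r_{j+1}>0}$. Now sum over $j<I$.
\end{proof}

Given $A\geq2$, let $z=\LL^{2A+14}$, and let $H$ be the least power of $5$ with $\log H\geq6\log z\log_2z$. Thus
\begin{equation}\label{sizeH}
\log H\ll_A\log_2N\log_3N.
\end{equation}
Call a sequence $(e_j)$ \emph{negligible} if $\sum_{0\leq j\leq I}|e_j|\ll I\LL^5z^{-1/2}$ for all $1\leq I\leq N/H$. Let $\mathcal{S}$ be the set of integers with no prime factor above $z$, and put $W=4\sum_{a\in\mathcal{S}}1/a\asymp\log z$.

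Let $f_0$ be either $\chi^*$ or $\mu_k^2\psi^*$. Its Dirichlet inverse $f_0^{-1}$ is bounded by $1$, since its Euler factors are $1-y$ or $(1-y)/(1-y^k)$, with $y=f_0(p)p^{-s}$. Given numbers $|u_j|\leq4$ with $u_0=0$, put $u(x)=u_j$ for $x\in B_j$, and
\begin{equation}\label{defw}
w(x)=\sum_{a\in\mathcal{S}}\frac{f_0^{-1}(a)}{a}u(x/a),\qquad\text{so that}\qquad\sum_{a\in\mathcal{S}}\frac{f_0(a)}{a}w(x/a)=u(x).
\end{equation}
We have $B_j/a\subset B_{\lfloor j/a\rfloor}$. Hence $w$ is constant on $B_j$, with a value that depends only on $u_0,\dots,u_j$. Also $|w|\leq W$, and $w=0$ on $B_0$.

\begin{proposition}\label{propcontrol} Assume GRH. Let $w'$ be constant on each block and zero on $B_0$, with $|w'|\leq W$. Put $b(p)=(w(p)+w'(p)\psi(p))\log p$. Then, uniformly in $u$ and $w'$,
\begin{equation*}
\frac1H\sum_{mp\in B_j}f_0(m)b(p)=u_j+O\Big(\frac1{\log z}\Big)+e_j,
\end{equation*}
where $(e_j)$ is negligible.
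\end{proposition}
\begin{proof} The case $j=0$ is trivial. Rankin's trick gives
\begin{equation}\label{rankin}
\sum_{\substack{m\in\mathcal{S}\\ m>\sqrt H}}\frac1m\leq H^{-1/(2\log z)}\prod_{p\leq z}\big(1-p^{-1+1/\log z}\big)^{-1}\ll\frac1{(\log z)^2}.
\end{equation}
We split the sum according to $m$.

\textit{Case 1:} $m\in\mathcal{S}$ and $m\leq\sqrt H$. Both $w$ and $w'$ are constant on $B_j/m$. Apply Lemma \ref{lemGRH} with $H/m$ in place of $H$ and with $c$ supported at $1$, for the principal character and for $\psi$. For $x\in B_j$ this gives $H^{-1}\sum_{p\in B_j/m}b(p)=w(x/m)/m$, with errors whose absolute values sum over $j\leq I$ to $O(IW\LL^3z^{-1/2}/m)$. After summing over $m$ these errors are negligible. By \eqref{defw} and \eqref{rankin}, the main terms add up to $u_j+O(1/\log z)$.

\textit{Case 2:} $m\in\mathcal{S}$ and $m>\sqrt H$. We use $|b(p)|\leq2W\ind_{p>z}\log p$. Apply Lemma \ref{lemGRH} with $\xi$ principal and $c$ the indicator of these $m$. The contribution is at most $2W\sum_mc(m)/m+2W|\rho(B_j)|/H$. The first term is $O(1/\log z)$ by \eqref{rankin}, and the second is negligible.

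\textit{Case 3:} $m\notin\mathcal{S}$. Let $\omega_z(m)$ count the primes above $z$ that divide $m$, and put
\begin{equation*}
c(\ell)=\sum_{mp=\ell}\frac{f_0(m)b(p)}{1+\omega_z(m)}\ll W\LL\qquad(\ell\leq2N).
\end{equation*}
If $n$ is not divisible by the square of a prime above $z$, we have Ramar\'e's identity
\begin{equation*}
\sum_{\substack{mp=n\\ m\notin\mathcal{S}}}f_0(m)b(p)=\sum_{\substack{q\ell=n\\ q>z}}f_0(q)c(\ell).
\end{equation*}
There are $O(IH/z)$ other integers $n\leq(I+1)H$, and for them both sides are $O(W\LL^2)$. On primes above $z$, the function $f_0$ is a non-principal character. So Lemma \ref{lemGRH}, with the second measure and with $c$ divided by $O(W\LL)$, shows that this case is negligible.
\end{proof}

We turn to the tools for the lower bounds, which are unconditional. In the rest of this subsection $H$ is a free parameter. Fix a sufficiently small constant $\epsilon_1>0$, and put
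\begin{gather*}
K=\exp(\LL^{1/3}),\qquad K_0=\exp((\log K)^{1-\epsilon_1}),\\
J=\lfloor\epsilon_1^2\log_2K\rfloor,\qquad\kappa=\exp\Big(\frac{\epsilon_1\log_2K}{2J}\Big).
\end{gather*}
For $1\leq j\leq J$, let $A_j=K_0^{\kappa^{2j-2}}$ and let $\mathcal{P}_j$ be the set of primes in $(A_j,A_j^\kappa)$. These are the sets of \cite[Section 2.1]{pilatte}. A product of one prime from each is less than $K$. We add the set $\mathcal{P}_0$ of primes in $(A_0,A_0^2)$, where $A_0=\exp(\LL^{1/10})$. Note that $2^J\leq\LL^{1/100}$ and $K_0\geq\exp(\LL^{1/4})$.

Let $\bp_0,\dots,\bp_J$ be independent, with $\bp_j=p\in\mathcal{P}_j$ having probability proportional to $1/p$. For $T\subset[J]=\{1,\dots,J\}$, write $\bp_T=\prod_{j\in T}\bp_j$. We need the following weak form of the decoupling inequality.

\begin{theorem}[Pilatte \cite{pilatte}; Tao and Ter\"av\"ainen \cite{tt}, Theorem 3.3]\label{thmdec} There is $c_0>0$ such that, for every interval $\mathcal{I}$ of length at least $\exp((\log K)^{2.01})$, all residues $b_p$, and all $g_1,g_2:\mathbb{Z}\to\CC$ bounded by $1$,
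\begin{equation*}
\EE\sum_{n\in\mathcal{I}}g_1(n)g_2(n+\bp_{[J]})\prod_{j=1}^J\big(\bp_j\ind_{n\equiv b_{\bp_j}\ (\mathrm{mod}\ \bp_j)}-1\big)\ll|\mathcal{I}|\,\LL^{-c_0}.
\end{equation*}
\end{theorem}

By Grothendieck's inequality, the same holds for functions with values in the unit ball of a Hilbert space, with an inner product in place of $g_1g_2$.

Put $\sigma_j(\beta)=\EE e(\bp_j\beta)$ and $Q=\LL^{20}$. Let $\mathfrak{M}_j$ be the set of $\beta\in\mathbb{R}/\mathbb{Z}$ within $1/A_j$ of a fraction with denominator at most $Q$. The next Lemma is derived in Appendix \ref{appB}.

\begin{lemma}\label{lemexp} Let $0\leq j\leq J$. If $\beta\notin\mathfrak{M}_j$, then $\sigma_j(\beta)\ll1/\log A_j$. If $\beta=a/r+\gamma$ with $\gcd(a,r)=1$, $r\leq Q$ and $|\gamma|\leq A_0^{-1/2}$, then
\begin{equation*}
\sigma_j(\beta)=\frac{\mu(r)}{\varphi(r)}\PP(\bp_j|\gamma|\leq1)+O\Big(\frac1{\log A_j}\Big).
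\end{equation*}
Multiplying $\gamma$ by $m\geq1$ changes this probability by $O(\log(2m)/\log A_j)$.
\end{lemma}

Let $\bn\in[1,\sqrt N]$ take the value $n$ with probability proportional to $1/n$. For $|F|\leq1$ and $t\geq1$,
\begin{equation}\label{invariance}
\EE F(\bn+t)=\EE F(\bn)+O\Big(\frac{\log2t}{\LL}\Big),\qquad\EE\,t\ind_{t|\bn}F(\bn)=\EE F(t\bn)+O\Big(\frac{\log2t}{\LL}\Big).
\end{equation}
Let $R=\lfloor\LL^{1/10}\rfloor$. For each $j\in[J]$ choose $\mathbf{r}_j$ uniformly in $\{1,\dots,R\}$, and take $\mathbf{r}_j$ fresh copies of $\bp_j$. Let $\bd$ be the product of all these primes, all choices being independent. Then $\bd\leq K^R\leq N^{1/4}$. For $T\subset[J]$, the laws of $\bd\bp_T$ and $\bd$ differ by $O(J/R)$ in total variation.

The next Proposition says that a sequence with small sums on homogeneous progressions is close to being periodic on most of them.

\begin{proposition}\label{propstructure} There is an absolute $c\in(0,1/40]$ with the following property. Let $0<\epsilon\leq1/2$, let $2\leq H\leq\LL^c$ be an integer, and put $G=H^{1-\epsilon}$. Let $f$ take values in the unit ball of a Hilbert space, and define
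\begin{equation*}
C(t)=\EE\langle f(\bd(\bn+t)),f(\bd\bn)\rangle,\qquad\Lambda=1+\max_{h\leq H}\EE\bigg\|\sum_{l=1}^hf(\bd(\bn+l))\bigg\|^2.
\end{equation*}
Then there are numbers $\nu_{a/r}\geq0$, indexed by the reduced fractions modulo $1$ with $2\leq r\leq G$, such that
\begin{equation*}
\sum_{a/r}r\nu_{a/r}\ll_\epsilon\Lambda,\qquad C(t)=\sum_{a/r}\nu_{a/r}e(at/r)+O_\epsilon(\Lambda/G)\quad(0\leq t\leq e^{3H}).
\end{equation*}
\end{proposition}
\begin{proof} We may take the Hilbert space to be complex. Define a positive measure of mass at most $1$ on $\mathbb{R}/\mathbb{Z}$ by
\begin{equation*}
d\nu(\alpha)=\bigg(\sum_{n\leq\sqrt N}\frac1n\bigg)^{-1}\EE\bigg\|\sum_{n\leq\sqrt N}\frac{f(\bd n)}{\sqrt n}e(-n\alpha)\bigg\|^2d\alpha.
\end{equation*}
Expanding the square, we get for $0\leq t\leq K^2$
\begin{equation}\label{spectral}
\widehat\nu(t):=\int e(t\alpha)d\nu(\alpha)=C(t)+O(\LL^{-2/3}).
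\end{equation}

\textit{Step 1: decoupling.} Let $1\leq h<K_0$, so that $h$ is coprime to the primes in $\mathcal{P}_1,\dots,\mathcal{P}_J$. For fixed $d$, consider
\begin{equation*}
\EE\sum_{n\leq x}\langle f(d(n+h\bp_{[J]})),f(dn)\rangle\prod_{j=1}^J(\bp_j\ind_{\bp_j|n}-1).
\end{equation*}
Write $n=hn'+a$. For fixed $a$, the condition $p|n$ puts $n'$ in one class modulo $p$. So by Theorem \ref{thmdec} this expression is $O(x\LL^{-c_0})$ when $x\geq\exp(\LL^{3/4})$. For all $x$ its modulus is at most $2^Jx$. By partial summation, the corresponding average over $\bn$ is $O(\LL^{-c_0}+\LL^{-1/5})$.

Now average over $\bd$ and expand the product. Up to sign, the term indexed by $U\subset[J]$ has the weight $\bp_U\ind_{\bp_U|\bn}$. We use \eqref{invariance} to replace $\bn$ by $\bp_U\bn$, and then we replace $\bd\bp_U$ by $\bd$. The term becomes $\EE C(h\bp_T)+O(J/R)$, where $T=[J]\setminus U$. With $c_1=\min(c_0,1/20)$, we obtain from \eqref{spectral}
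\begin{equation}\label{alternating}
\sum_{T\subset[J]}(-1)^{|T|}\EE\widehat\nu(h\bp_T)\ll\LL^{-c_1}\qquad(1\leq h<K_0).
\end{equation}

\textit{Step 2: removing the terms with $T\neq\emptyset$.} We claim that, for $j\geq1$ and all $\beta$,
\begin{equation}\label{compare}
\sigma_j(\beta)-\EE\sigma_j(\bp_0\beta)\ll\frac{\log A_0}{\log K_0}\leq\LL^{-1/10}.
\end{equation}
If $\beta=a/r+\gamma\in\mathfrak{M}_j$, this follows from Lemma \ref{lemexp}, because $\bp_0\nmid r$ and $\bp_0|\gamma|\leq A_0^{-1/2}$. If $\beta\notin\mathfrak{M}_j$, it is enough to show that at most one $p\in\mathcal{P}_0$ has $p\beta\in\mathfrak{M}_j$. Two such primes $p\neq p'$ would put $\beta$ within $1/A_j$ of fractions $b/(pr)$ and $b'/(p'r')$ with $r,r'\leq Q$. These fractions are equal, since $A_j>2A_0^4Q^2$. Their reduced denominator divides $\gcd(pr,p'r')\leq Q$, which gives the contradiction $\beta\in\mathfrak{M}_j$.

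Apply \eqref{alternating} with $h\leq H$ and with $h\bp_0$, average, and subtract. For $T\neq\emptyset$, pick $j\in T$ and use \eqref{compare} with $\beta=h\alpha\bp_{T\setminus\{j\}}$. Only $T=\emptyset$ survives, and so
\begin{equation*}
\widehat\nu(h)=\int\sigma_0(h\alpha)d\nu(\alpha)+O(\LL^{-c_1})\qquad(|h|\leq H).
\end{equation*}
Take $c=c_1/3$ and put $D_h(\alpha)=\sum_{l=1}^he(l\alpha)$. Expanding the squares and using \eqref{invariance} and \eqref{spectral}, we find that
\begin{equation}\label{energy}
\int\Psi\,d\nu\ll\Lambda,\qquad\text{where}\quad\Psi(\alpha)=\frac1H\sum_{h\leq H}\EE|D_h(\bp_0\alpha)|^2.
\end{equation}

\textit{Step 3: the size of $\Psi$.} For $\alpha=a/r+\gamma\in\mathfrak{M}_0$, put $\tau=\PP(\bp_0|\gamma|\leq1)$. Lemma \ref{lemexp} and the formula for Ramanujan sums give, for $1\leq h\leq H$,
\begin{equation*}
\sigma_0(h\alpha)=\frac{\tau}{\varphi(r)}\sum_{\substack{b\bmod r\\ \gcd(b,r)=1}}e(hb/r)+O\Big(\frac{\log H}{\log A_0}\Big).
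\end{equation*}
For $\alpha\notin\mathfrak{M}_0$ this holds with $\tau=0$. Indeed, either $h\alpha\notin\mathfrak{M}_0$, or the denominator attached to $h\alpha$ exceeds $Q/H$. Hence
\begin{equation*}
\Psi(\alpha)=\tau\Psi_r+(1-\tau)\frac{H+1}2+o(1),\qquad\Psi_r=\frac1{H\varphi(r)}\sum_{\substack{b\bmod r\\ \gcd(b,r)=1}}\ \sum_{h\leq H}|D_h(b/r)|^2.
\end{equation*}
We have $H^{-1}\sum_{h\leq H}|D_h(\beta)|^2\gg\min(H,1/|\beta|)^2$ for $|\beta|\leq1/2$. Thus $\Psi_1\gg H^2$, and for $2\leq r\leq H$ the term $b=1$ gives $\Psi_r\gg r$. Let $r>H$. If $\varphi(r)\geq2^{\omega(r)+1}H$, there are at least $\varphi(r)/(2H)$ admissible $b\leq r/H$, so $\Psi_r\gg H$. Otherwise $r\ll_\epsilon H^{1+\epsilon}$, and $b=1$ gives $\Psi_r\gg_\epsilon G$.

So $\Psi\gg r$ on the arcs of $\mathfrak{M}_0$ with $2\leq r\leq G$, and $\Psi\gg_\epsilon G$ everywhere else. Let $\nu_{a/r}$ be the mass of the arc around $a/r$. By \eqref{energy}, $\sum r\nu_{a/r}\ll\Lambda$, and the remaining mass is $O_\epsilon(\Lambda/G)$. On the arcs, $|t\gamma|\leq e^{3H}/A_0\leq1/G$. The formula for $C(t)$ now follows from \eqref{spectral}.
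\end{proof}

By \eqref{invariance}, the Proposition implies that for $0\leq t\leq e^{3H}$
\begin{equation}\label{delta}
\Delta(t):=\EE\|f(\bd(\bn+t))-f(\bd\bn)\|^2=\sum_{a/r}\nu_{a/r}|e(at/r)-1|^2+O_\epsilon(\Lambda/G).
\end{equation}

\subsection{Proof of Theorem \ref{thm1}}
\begin{proof}[Proof of a)] The argument is a spectral form of the generalized Borwein--Choi--Coons analysis in \cite{tao}. Apply Proposition \ref{propstructure} with $H=\lfloor\LL^c\rfloor$ and $\epsilon=1/2$. By complete multiplicativity, $\bd$ plays no role in $C$, $\Lambda$ or $\Delta$. For $h\leq H$,
\begin{equation*}
|S_f(n+h)-S_f(n)|\leq\min(|S_f(n+h)|,\LL)+\min(|S_f(n)|,\LL).
\end{equation*}
Treating $n<H$ trivially, we get $\Lambda\ll1+V(f;N)$. So it suffices to prove that $\Lambda\gg\log G$, and we may assume that $\Lambda\leq\log G$.

Let $M(m)$ be the sum of the $\nu_{a/r}$ with $m|r$. Since $C(0)=1$, we have $M(1)=1+o(1)$. The fractions with $r>y:=(\log G)^2$ have total weight $o(1)$, and every $r$ that occurs has a prime factor. Hence $\sum_{p\leq y}M(p)\geq1/2$.

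Let $p\leq y$, and write $\lcm(1,\dots,\lfloor G\rfloor)=p^sv$ with $p\nmid v$. Let $j\geq0$ with $p^{j+1}\leq\sqrt G$. An integer $r\leq G$ divides $p^jv$ exactly when $p^{j+1}\nmid r$. So \eqref{delta} gives
\begin{equation*}
\frac1{p^s}\sum_{l=1}^{p^s}\Delta(lp^jv)=2M(p^{j+1})+O(\Lambda/G).
\end{equation*}
On the other hand, restrict $\bn$ to the multiples of $p^j$. By multiplicativity and \eqref{invariance}, $\Delta(p^jt)\geq p^{-j}\Delta(t)-O(1/\LL)$. Therefore
\begin{equation*}
p^{j+1}M(p^{j+1})\geq pM(p)-O(p^{j+1}\Lambda/G).
\end{equation*}
Sum this over all such $p$ and $j$. The prime powers dividing $r$ add up to at most $2r$, so the left side is $O(\Lambda)$. The right side is
\begin{equation*}
\sum_{p\leq y}pM(p)\Big\lfloor\frac{\log G}{2\log p}\Big\rfloor-O\Big(\frac{y\Lambda}{\sqrt G}\Big)\gg\log G.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of b)] Take $z$ and $H$ as in \eqref{sizeH}, and $f_0=\chi^*$. Let $\widetilde S$ agree with $S_{f_0}$ at the multiples of $H^2$ and be linear in between. By \eqref{digits}, its slope has modulus $H^{-2}$. Put
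\begin{equation*}
E(x)=S_f(x)-S_{f_0}(x)+\widetilde S(x),\qquad s_j=HE(jH).
\end{equation*}
We define $f$ one block at a time. Its values at the primes up to $jH$ determine $s_0,\dots,s_j$. These determine $u_0,\dots,u_j$ by the rule of Lemma \ref{lemgreedy}, and hence $w$ on $B_j$. For $p\in B_j$ set
\begin{equation*}
f(p)=f_0(p)e^{i\theta_p},\qquad\theta_p=\frac{2\log p}{H^2}\operatorname{Im}\big(w(p)\overline{\chi(p)}\big).
\end{equation*}
Then $i\theta_pf_0(p)=b(p)/H^2$, where $b$ is as in Proposition \ref{propcontrol} with $w'=-\overline w$.

For $n\leq2N$ we have $f(n)=f_0(n)e^{i\Theta(n)}$, where $\Theta(n)=\sum_{p^l\|n}l\theta_p\ll W\LL/H^2$. If no square of a prime above $H$ divides $n$, then
\begin{equation*}
f(n)-f_0(n)=\frac1{H^2}\sum_{mp=n}f_0(m)b(p)+O\Big(\frac{W^2\LL^2}{H^4}\Big).
\end{equation*}
There are $O(I)$ other integers $n\leq(I+1)H$, and for them the same holds with error $O(W\LL/H^2)$. So Proposition \ref{propcontrol} gives
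\begin{equation*}
|s_{j+1}-s_j-u_j|\leq1+o(1)+|e_j|,
\end{equation*}
with $(e_j)$ negligible. The term $1$ comes from $\widetilde S$. By Lemma \ref{lemgreedy} and the choice of $z$, for each $I\leq N/H$ at most $I\LL^{-A}$ indices $j\leq I$ have $|s_j|>4$.

Take $I=\lfloor X/H\rfloor$. All but at most $X\LL^{-A}$ integers $n\leq X$ lie in a block $B_j$ with $|s_j|\leq4$. For these $n$ we have $E(n)\ll W\LL/H$, and hence by \eqref{digits}
\begin{equation*}
S_f(n)=S_{f_0}(n\bmod H^2)+O(1).
\end{equation*}
Now \eqref{lowdigits} and \eqref{sizeH} give the last claim of the Theorem. Since $A\geq2$, they also give
\begin{equation*}
\sum_{n\leq X}\min(|S_f(n)|,\LL)^2\ll_AX\log_2N\log_3N\qquad(X\leq N).
\end{equation*}
Partial summation yields the bound for $V(f;N)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
\begin{proof} Let $z=\LL^{30}$, let $H$ be the least power of $5$ above $z^2$, and put $x_0=N/\LL^2$. We obtain $g$ from $g_0=\psi^*$ by changing the sign at some primes in $(x_0,N]$. Put $U(x)=\sum_{p\leq x}(g(p)-g_0(p))$. Let $Z(n)=0$ for $n\leq x_0$, and
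\begin{equation*}
Z(n)=-S_{g_0}(H^2\lfloor n/H^2\rfloor)-\sum_{m\geq2}g_0(m)U(n/m)\qquad(x_0<n\leq N).
\end{equation*}
Since $x_0>\sqrt N$, we have $S_g(n)=S_{g_0}(n)+\sum_{m\geq1}g_0(m)U(n/m)$ for $n\leq N$. So by \eqref{digits}
\begin{equation}\label{tracking}
S_g(n)=S_{g_0}(n\bmod H^2)+U(n)-Z(n)\qquad(x_0<n\leq N).
\end{equation}
Go through the primes $p\in(x_0,N]$ in increasing order. The integer $Z(p)$ depends only on earlier choices. Change the sign at $p$ exactly when
\begin{equation*}
\psi(p)\big(U(p-1)-Z(p)\big)\geq2.
\end{equation*}
Each change moves $U$ by $2$ towards $Z$ without passing it. Let $Z_1(x)$ and $Z_2(x)$ be the maximum of $|Z|$ and the total variation of $Z$ on $[1,x]$. It follows that they also bound the maximum of $|U|$ and the total variation of $U$ there. Both vanish for $x\leq x_0$, and
\begin{equation*}
Z_1(x)\leq2\LL+\sum_{m\geq2}Z_1(x/m),\qquad Z_2(x)\leq\frac x{H^2}+\sum_{m\geq2}Z_2(x/m).
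\end{equation*}
As $\sum_{m\geq2}m^{-2}<2/3$, induction gives $Z_1(x)\leq6\LL(x/x_0)^2$ and $Z_2(x)\leq3x^2/(x_0H^2)$. Thus $|U-Z|\leq12\LL^5$ on $[1,N]$, and $Z(n)\neq Z(n-1)$ for at most $3N\LL^2/H^2$ integers $n\leq N$.

Call a block $B_j\subset(x_0,N]$ of length $H$ \emph{good} if it contains no such $n$, and contains at least $6\LL^5$ primes with each of the two values of $\psi$. Apply Lemma \ref{lemGRH} with $c$ supported at $1$, for the principal character and for $\psi$. It shows that all but $O(N\LL^{-12}/H)$ of these blocks are good.

At the end of a good block we have $|U-Z|\leq1$, and this persists through the next block if that one is good too. So $|U-Z|\leq1$ outside a set of $O(N\LL^{-12})$ integers, and $\sum_{n\leq N}|U(n)-Z(n)|^2\ll N$. By \eqref{tracking} and \eqref{lowdigits}, the range $x_0<n\leq N$ contributes $O(N\log_2N)$ to $\sum|S_g(n)|^2$. The range $n\leq x_0$ contributes at most $4\LL^2x_0=4N$.
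\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
\begin{proof}[Proof of a)] We may assume that $\epsilon\leq1/2$, and that $H$ is an integer which is large in terms of $k$ and $\epsilon$. Apply Proposition \ref{propstructure}, and take $t=\lcm(1,\dots,\lfloor G\rfloor)$ in \eqref{delta}. The main term vanishes, so $\Delta(t)\ll\Lambda/G$.

Let $y=G^{1/k}$ and $y<p\leq2y$, so that $p^k\nmid t$. Since $\sum_qq^{-2}<1/2$, the number of $n\leq x$ with $p^k|n$ and $n+t$ $k$-free is at least
\begin{equation*}
\frac x{p^k}-1-\sum_{\substack{q\neq p\\ q^k\leq x+t}}\Big(\frac x{p^kq^k}+1\Big)\geq\frac x{2p^k}-O(\sqrt{x+t}).
\end{equation*}
By partial summation over $x\geq t$, this event has probability at least $p^{-k}/2-O(H/\LL)$ for $\bn$. Put $\Sigma=\sum_{y<p\leq2y}p^{-k}\asymp_ky^{1-k}/\log y$. The union of these events has probability at least $\Sigma/2-\Sigma^2-O(H^2/\LL)\gg\Sigma$.

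Outside an event of probability $O(H/\LL)$, the integer $\bd$ is squarefree and coprime to $\bn+t$, because it is a product of at most $JR$ random primes above $K_0$. On the rest of the union, $f(\bd\bn)=0$ and $\|f(\bd(\bn+t))\|=1$. So $\Delta(t)\gg\Sigma$, and
\begin{equation*}
\Lambda\gg G\Sigma\gg\frac{G^{1/k}}{\log G}\gg H^{1/k-\epsilon}.
\end{equation*}
Since $\bd(\bn+H)\leq N$, this proves the first claim. The second follows by taking $H=\LL^c$ and writing the sum as a difference of two initial sums.
\end{proof}

\begin{proof}[Proof of b)] Take $z$ and $H$ as in \eqref{sizeH}. Put $g_0=\psi^*$, $f_0=\mu_k^2g_0$, $f=\mu_k^2g$ and $s_j=(z/H)S_f(jH)$. As before, the values of $g$ up to $jH$ determine $u_j$, and hence $w$ on $B_j$. Both are now real. Let $g(p)=g_0(p)$ for $p\leq H$ and for $p>2N$. For the other primes, in increasing order, set $g(p)=-g_0(p)$ with conditional probability
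\begin{equation*}
\frac{\log p}{2z}\big(W-w(p)\psi(p)\big)\in\Big[0,\frac{W\log p}z\Big],
\end{equation*}
and $g(p)=g_0(p)$ otherwise. Then $\eta_p=g(p)-g_0(p)$ has conditional mean $b(p)/z$, where $b$ is as in Proposition \ref{propcontrol} with $w'=-W$ outside $B_0$. For $n\leq2N$,
\begin{equation}\label{expansion}
f(n)=f_0(n)+\sum_{mp=n}f_0(m)\eta_p+O\bigg(\sum_{\substack{pq|n\\ p<q}}|\eta_p\eta_q|+\LL\sum_{p>H}\ind_{p^2|n}\bigg).
\end{equation}
We sum this over $n\in B_j$ and multiply by $z/H$.

Since $\EE|\eta_p\eta_q|\leq4W^2z^{-2}\log p\log q$, the error term contributes $O(IW^2\LL^2/z+Iz\LL/H)$ in expectation to the blocks with $j\leq I$.

For the first term, write $\mu_k^2(n)=\sum_{d^k|n}\mu(d)$. Each $d\leq z^2$ contributes $O(\LL)$ to $\sum_{n\in B_j}f_0(n)$. The larger $d$ contribute $O(IH/z^2)$ in total to the blocks with $j\leq I$. So the first term is negligible.

In the second term we replace $\eta_p$ by $b(p)/z$. A prime $p>H$ has at most one multiple in $B_j$, and $O(H\LL)$ primes have one. The change is therefore $z/H$ times a sum of $O(H\LL)$ bounded martingale differences, and its expected modulus is $O(z\sqrt{\LL/H})$.

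Proposition \ref{propcontrol} holds for every outcome. It now gives $s_{j+1}=s_j+u_j+o(1)+e_j$, where $(\EE|e_j|)$ is negligible. Apply Markov's inequality for $I=N/H$ and for the powers of $2$ below it. We find an outcome with $\sum_{j\leq I}|e_j|\ll I\LL^6z^{-1/2}=I\LL^{-A-1}$ for all $1\leq I\leq N/H$. By Lemma \ref{lemgreedy}, all but at most $X\LL^{-A}$ integers $n\leq X$ lie in a block with $|s_j|\leq4$. For these $n$ we have $|S_f(n)|\leq2H$, and \eqref{sizeH} completes the proof.
\end{proof}

\appendix
\section{}
\subsection{Lemma \ref{lemGRH}}\label{appA}
\begin{proof} It suffices to prove the bound $O(X\LL^3z^{-1/2})$ for the blocks that tile $(X,2X]$, where $X=2^sH\leq N$. Put $\eta=H/(zX)$ and $F(x)=\rho((x,e^\eta x])$. Then $\eta^{-1}\int_{B_j}F(x)dx/x=\int\phi\,d\rho$, where $0\leq\phi\leq1$, and $\phi=\ind_{B_j}$ outside two intervals of length $O(H/z)$. Every interval $E\subset(0,4N]$ has $|\rho|(E)\ll\LL(1+|E|)$. Hence
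\begin{equation*}
\sum_{B_j\subset(X,2X]}|\rho(B_j)|\leq\frac1\eta\int_X^{2X}|F(x)|\frac{dx}x+O\Big(\frac{X\LL}z\Big).
\end{equation*}
On $(X,2X]$ we have $F=\sum_YF_Y$, where $Y=2^lz\leq4X$, and $F_Y$ is defined by restricting $\lambda$ to $(Y,2Y]$ and $m$ to $m\leq4X/Y$. Under GRH, the explicit formula \cite[Chapter 5]{ik} gives
\begin{equation*}
\int_{(Y,2Y]}y^{-it}d\lambda(y)\ll\sqrt Y\log^2(Y(2+|t|)),
\end{equation*}
with a partial summation in the case of the second measure. The mean value theorem \cite[Theorem 9.1]{ik} gives
\begin{equation*}
\int_{-T}^T\bigg|\sum_{m\leq4X/Y}c(m)m^{-it}\bigg|^2dt\ll\Big(T+\frac XY\Big)\frac XY.
\end{equation*}
In the variable $\log x$, the Fourier transform of $\eta^{-1}F_Y$ is the product of this integral over $y$, this Dirichlet polynomial, and a factor $O(\min(1,1/|\eta t|))$. By Plancherel's theorem and a dyadic splitting of the range $|t|>1/\eta$,
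\begin{equation*}
\frac1{\eta^2}\int_0^\infty|F_Y(x)|^2\frac{dx}x\ll\LL^4X\Big(\frac1\eta+\frac XY\Big)\ll\frac{\LL^4X^2}z.
\end{equation*}
Now apply the Cauchy--Schwarz inequality and sum over the $O(\LL)$ values of $Y$.
\end{proof}

\subsection{Lemma \ref{lemexp}}\label{appB}
\begin{proof} Let $A_0\leq x\leq K$ and $\vartheta(x)=\sum_{p\leq x}e(p\beta)\log p$. If $\beta$ is not within $Q/x$ of a fraction with denominator at most $Q$, then Dirichlet's theorem and Vinogradov's estimate \cite[Theorem 13.6]{ik} give $\vartheta(x)\ll x\LL^{-6}$.

Suppose that $\beta=a/r+\gamma$ as in the statement. Then
\begin{equation*}
\vartheta(x)=\frac{\mu(r)}{\varphi(r)}\int_0^xe(\gamma y)dy+O(x\LL^{-6}).
\end{equation*}
For $|\gamma|\leq Q/x$ this is the Siegel--Walfisz theorem. For $|\gamma|>Q/x$ the integral is $O(x/Q)$, and the previous bound applies, since no other fraction with denominator at most $Q$ is that close to $\beta$.

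We have $\sum_{p\in\mathcal{P}_j}1/p\asymp1$. Partial summation reduces the problem to the integral of $e(\gamma y)/(y\log y)$ over the interval defining $\mathcal{P}_j$. The part with $y>1/|\gamma|$ is $O(1/\log A_j)$, by integration by parts. On the rest, replacing $e(\gamma y)$ by $1$ costs $O(1/\log A_j)$. Mertens' theorem now gives the stated formula and the last assertion. Finally, let $\beta\notin\mathfrak{M}_j$. Either $\beta$ has such a representation and the probability in the formula is zero, or $\vartheta(x)\ll x\LL^{-6}$ throughout. In both cases $\sigma_j(\beta)\ll1/\log A_j$.
\end{proof}

\end{document}
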